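# Metastability for the Curie–Weiss model with spin glass disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Glauber dynamics for the Curie–Weiss model whose couplings are perturbed by independent Gaussian variables of variance $1/N$, that is, for the Sherrington–Kirkpatrick model with a ferromagnetic interaction. Disorder of this size changes the exponential rate of the metastable transition time. We show that the rate equals the barrier of the free energy at fixed magnetisation, and is therefore given by the Parisi formula. This holds in the whole ferromagnetic phase, including the region where the saddle and the wells break replica symmetry. The Parisi formula also gives the rate for the dilute Curie–Weiss model with bounded mean degree $d$, up to an error $O(d^{-1/6})$. The proof combines potential theory with a weak Poincaré inequality for the spin glass in a field, which we derive from Lopatto's description of the Parisi measure.

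## 1. Introduction and main results

Mean-field ferromagnets with random couplings are the basic test case for the effect of bond disorder on metastability. For the dilute Curie–Weiss model with fixed edge probability, Bovier, Marello and Pulvirenti [BMP] proved that the mean transition time agrees with that of the Curie–Weiss (CW) model up to a random factor of order one. Den Hollander and Jovanovski [HJ] obtained agreement up to a polynomial factor by pathwise methods. The comparison has since been extended to inhomogeneous couplings [BHMPS] and to Potts spins [DLPS]. In all these works the couplings have variance $O(N^{-2})$, which is too small to affect the exponential rate.

The disorder competes with the mean interaction when its variance is of order $1/N$. This happens in the dilute model with bounded mean degree, and in the model of Sherrington and Kirkpatrick (SK) [SK], whose couplings are Gaussian with mean $J/N$ and variance $1/N$. The equilibrium theory of the latter is well developed. The free energy is given by the Parisi formula for $J=0$ (Guerra [G], Talagrand [T]), and Chen [C14] extended this to $J>0$. The Parisi measure was recently described by Lopatto [L1, L2, L3].

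For the dynamics, Monthus and Garel [MG] observed numerically that the time to reverse the magnetisation grows exponentially in $N$. A bottleneck argument bounds the rate from below by a free energy barrier. The difficulty is the matching upper bound. In contrast to the random field CW model [BBI], no finite set of order parameters approximates the Hamiltonian, and each level set of the magnetisation is itself a spin glass. At high temperature such level sets can be treated by functional inequalities [BBD]. At low temperature the spin glass has traps with exponentially long lifetimes (Sellke [S25]), and barriers of this kind could obstruct the passage over the saddle.

We prove that they do not. To our knowledge, this is the first determination of a metastable rate whose saddle breaks replica symmetry.

The closest earlier work is the preprint [O], which proves subexponential mixing from a typical initial state when $J=h=0$. Three ideas used below appear there: continuing the Parisi martingale with independent noise, joining configurations by rotating Gaussian inputs, and combining Gaussian smoothing with the log-concavity of the disorder given the spins. The underlying iterations are due to Bolthausen [B], Montanari [M] and, with a field, Sellke [S24]; see also [EMS] for their use in sampling.

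Metastability requires control at every magnetisation, and down to sets of exponentially small mass. We obtain it by conditioning the disorder on two replicas and using disorder chaos. The resulting inequality is then fed into the potential theoretic approach [BH].

### 1.1. Glauber dynamics for the model

Let $\mathcal S_N=\{-1,1\}^N$ and let $g=(g_{ij})_{i\le j}$ be independent standard Gaussian variables. Let $G=G(g)$ be the symmetric matrix with $G_{ij}=g_{ij}/\sqrt N$ for $i<j$ and $G_{ii}=\sqrt2 g_{ii}/\sqrt N$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. With $m(\sigma)=N^{-1}\sum_i\sigma_i$, $J\ge0$ and $h\in\mathbb R$, set

$$H_N(\sigma)=NE(m(\sigma))-K_g(\sigma),\qquad E(m)=-\tfrac J2m^2-hm,\qquad K_g(\sigma)=\tfrac12\langle\sigma,G\sigma\rangle .$$

Up to an additive constant, this is the Ising Hamiltonian with couplings $J/N+g_{ij}/\sqrt N$ and field $h$. The Gibbs measure $\mu_{\beta,N}=e^{-\beta H_N}/Z_{\beta,N}$ is reversible for the Metropolis chain

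$$p_N(\sigma,\sigma')=N^{-1}e^{-\beta[H_N(\sigma')-H_N(\sigma)]_+},\qquad\sigma\sim\sigma' .$$

Here $\sigma\sim\sigma'$ means that the configurations differ at one site, and the chain stays put with the remaining probability. We write $\mathbb P_\nu,\mathbb E_\nu$ for the chain started from $\nu$ at fixed disorder, and $\tau_A$ for the first positive time at which it is in $A$. The symbols $\mathbb P,\mathbb E$ refer to the disorder and to auxiliary randomness.

Let $\Gamma_N$ be the range of $m(\cdot)$. For $m\in[-1,1]$, let $m(N)$ be a closest point of $\Gamma_N$, and put

$$\mathcal S_N[m]=\{\sigma:m(\sigma)=m(N)\},\qquad \mu^m=\mu_{\beta,N}(\,\cdot\mid\mathcal S_N[m]).$$

We call $\mathcal S_N[m]$ a *slice*. The measure $\mu^m$ does not depend on $J$ or $h$.

### 1.2. The Parisi formula and the free energy landscape

Fix $\beta>0$. For a probability measure $\zeta$ on $[0,1]$, put $\alpha(t)=\zeta([0,t])$ and let $u=u^\zeta$ solve

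$$u_t+\tfrac{\beta^2}2\big(u_{xx}+\alpha(t)u_x^2\big)=0,\qquad u(1,x)=\log2\cosh x .$$

For $y\in\mathbb R$, let $Z^y_g=\sum_\sigma e^{\beta K_g(\sigma)+yNm(\sigma)}$. The Parisi formula [G, T] states that

$$\lim_{N\to\infty}\frac1N\mathbb E\log Z_g^y=P(y):=\min_\zeta\Big\{u^\zeta(0,y)-\frac{\beta^2}2\int_0^1t\,\alpha(t)\,dt\Big\}.\tag{1.1}$$

The minimiser $\zeta_y$ is unique [AC].

**Theorem 1.1 (Lopatto).** *For all $\beta>0$ and $y\in\mathbb R$, the support of $\zeta_y$ is an interval $[q_0,q_1]$, possibly a single point. For $y=0$ one has $q_0=0$, and $q_1>0$ if and only if $\beta>1$.*

The case $y=0$, $\beta\le1$ is classical [ALR], and the case $y=0$, $\beta>1$ is [L2]. For $y\neq0$, the region up to the de Almeida–Thouless line is covered by [L1], and the remaining region is the subject of the recent preprint [L3]. We could not consult the full text of [L3], and use it only through the statement above. Theorems 1.3 and 1.4 rest on that statement, while Theorem 1.5 does not.

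Define

$$s(m)=\inf_y\,[P(y)-ym],\qquad f(m)=E(m)-\beta^{-1}s(m),\qquad m\in[-1,1].$$

Thus $f$ is the CW free energy with the entropy replaced by $s$.

**Lemma 1.2.** *(i) The function $s$ is continuous. Almost surely, uniformly in $m$,*

$$\sum_{\sigma\in\mathcal S_N[m]}e^{-\beta H_N(\sigma)}=e^{-\beta Nf(m)+o(N)}.$$

*(ii) Let $h=0$, so that $f$ is even. If $J>\max(1,1/\beta)$, there is $m_0\in(0,1)$ such that $f$ is strictly decreasing on $[0,m_0]$ and strictly increasing on $[m_0,1]$. Otherwise $f$ is increasing on $[0,1]$.*

So $J>\max(1,1/\beta)$ is exactly the ferromagnetic phase. This boundary goes back to Toulouse [To]; see also [C14, P]. We include a short proof of the lemma.

### 1.3. Main results

For $-1<m_1<m_2<1$, define the barrier

$$\mathcal B(m_1,m_2)=\beta\Big[\max_{[m_1,m_2]}f-f(m_1)\Big].$$

Put $A=\mathcal S_N[m_1]$ and $B=\mathcal S_N[m_2]$. The last-exit biased distribution $\nu_{A,B}$ is the probability measure on $A$ proportional to $\mu_{\beta,N}(\sigma)\mathbb P_\sigma(\tau_B<\tau_A)$. We say that *the Arrhenius law holds for $(m_1,m_2)$* if, almost surely,

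$$\lim_{N\to\infty}\frac1N\log\mathbb E_{\nu_{A,B}}[\tau_B]=\mathcal B(m_1,m_2)\tag{1.2}$$

and, for every $\varepsilon>0$,

$$\lim_{N\to\infty}\mathbb P_{\mu^{m_1}}\Big(\Big|\frac1N\log\tau_B-\mathcal B(m_1,m_2)\Big|>\varepsilon\Big)=0 .\tag{1.3}$$

The first statement concerns the quantity studied in [BMP]. The second concerns a start from a typical equilibrium configuration of the slice.

**Theorem 1.3 (Metastable transition time).** *Let $\beta>0$ and $J>\max(1,1/\beta)$. There is $h_0>0$ with the following property. Let $0\le h\le h_0$, and let $m_-$ and $m_+$ minimise $f$ on $[-1,0]$ and on $[0,1]$, respectively. Then the Arrhenius law holds for $(m_-,m_+)$. For $h=0$ the rate is*

$$\mathcal B(m_-,m_+)=\max_y\Big[P(y)-\frac{y^2}{2\beta J}\Big]-P(0).\tag{1.4}$$

Thus, on the exponential scale, the reversal time is the ratio of the partition function of the ferromagnet to that of the pure spin glass. For $\beta>1$ the saddle $m=0$ has full replica symmetry breaking.

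For an arbitrary field, we obtain the time needed to leave a well and to descend to the same level on the other side.

**Theorem 1.4 (Lifetime of a well).** *Let $\beta>0$, $J\ge0$ and $h\in\mathbb R$. The Arrhenius law holds for all $-1<m_1<m_2<1$ such that $f(m_1)=\min_{[-1,m_2]}f$.*

The field is taken small in Theorem 1.3 only to exclude trapping during the rest of the descent. We do not address that question for large fields, nor the subexponential corrections.

Finally, let $a_{ij}$ be independent Bernoulli variables with mean $d/N$, and consider the Metropolis chain for

$$H_N^{\rm dil}(\sigma)=-d^{-1/2}\sum_{i<j}a_{ij}\sigma_i\sigma_j .$$

This is the model of [BMP] with $p=d/N$, zero field and inverse temperature $\beta\sqrt d$. Its couplings have mean $\sqrt d/N$ and variance asymptotic to $1/N$. Let $\ominus,\oplus$ be the constant configurations.

**Theorem 1.5 (Dilute model).** *For every $\beta>0$ there is $C$ such that, for every $d\ge1$, with probability tending to one,*

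$$\Big|\frac1N\log\mathbb E_\ominus[\tau_\oplus]-\Big(\frac{\beta\sqrt d}2-P(0)\Big)\Big|\le Cd^{-1/6}.$$

The CW approximation would replace $P(0)$ by $\log2$, and the replica symmetric approximation would replace it by $\log2+\beta^2/4$. For $\beta>1$ and large $d$, both give the wrong rate.

### 1.4. Proof of the main theorems

For $F:\mathcal S_N\to\mathbb R$, put

$$w(F)=\sum_\sigma e^{-\beta H_N(\sigma)}F(\sigma),\qquad\mathcal D(F)=\frac12\sum_{\sigma,\sigma'}e^{-\beta H_N(\sigma)}p_N(\sigma,\sigma')\,[F(\sigma)-F(\sigma')]^2 .$$

Let $h_{A,B}$ be the function that equals $1$ on $A$ and $0$ on $B$ and is harmonic elsewhere. By the Dirichlet principle it minimises $\mathcal D$ under these boundary conditions. Moreover [BH, Chapter 7],

$$Z_{\beta,N}\operatorname{cap}(A,B)=\mathcal D(h_{A,B}),\qquad\mathbb E_{\nu_{A,B}}[\tau_B]=\frac{w(h_{A,B})}{\mathcal D(h_{A,B})}.\tag{1.5}$$

Our central estimate is the following.

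**Theorem 1.6 (Weak Poincaré inequality).** *Let $I\subset(-1,1)$ be a compact interval and $\eta>0$. There is $c>0$, which can be chosen uniformly for $h$ in bounded sets, such that almost surely the following holds for large $N$. For all $m,m'\in I$ and all $F:\mathcal S_N\to[0,1]$,*

$$\sum_{\sigma,\sigma'}\mu^m(\sigma)\mu^{m'}(\sigma')[F(\sigma)-F(\sigma')]^2\le e^{N(\beta\max_If+\eta)}\,\mathcal D(F)+e^{-cN}.$$

It controls both the denominator and the numerator in (1.5).

**Theorem 1.7.** *For all $-1<m_1<m_2<1$, almost surely,*

$$\lim_{N\to\infty}\frac1N\log\Big(Z_{\beta,N}\operatorname{cap}(\mathcal S_N[m_1],\mathcal S_N[m_2])\Big)=-\beta\max_{[m_1,m_2]}f .$$

**Proposition 1.8.** *Let $(m_1,m_2)$ be as in Theorem 1.4, or equal to $(m_-,m_+)$ as in Theorem 1.3 with $h_0$ small enough. Put $\mathcal W=e^{-\beta Nf(m_1)}$ and $\mathcal B=\mathcal B(m_1,m_2)$. Almost surely, uniformly over $F:\mathcal S_N\to[0,1]$ that vanish on $\{m(\sigma)\ge m_2(N)\}$,*

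$$w(F)\le e^{o(N)}\Big(\mathcal W+\sqrt{\mathcal W e^{N\mathcal B}\mathcal D(F)}\Big).$$

*Proof of Theorems 1.3 and 1.4.* Theorem 1.7 gives $\mathcal D(h_{A,B})=\mathcal We^{-N\mathcal B+o(N)}$. The chain cannot skip a slice, so Proposition 1.8 applies to $h_{A,B}$ and gives $w(h_{A,B})\le\mathcal We^{o(N)}$. The reverse bound follows from $h_{A,B}=1$ on $A$ and Lemma 1.2. With (1.5), this proves (1.2).

Let $m^*$ maximise $f$ on $[m_1,m_2]$. By stationarity, at each given time the chain started from $\mu^{m_1}$ is in $\mathcal S_N[m^*]$ with probability at most

$$\mu_{\beta,N}(\mathcal S_N[m^*])/\mu_{\beta,N}(A)=e^{-N\mathcal B+o(N)}.$$

A union bound over times gives the lower bound on $\tau_B$ in (1.3).

For the upper bound, let $\lambda=e^{-N(\mathcal B+\varepsilon)}$. Set $F(\sigma)=1-\mathbb E_\sigma[(1-\lambda)^{\tau_B}]$ if $m(\sigma)<m_2(N)$, and $F(\sigma)=0$ otherwise. On the first set, the Markov property gives $F-p_NF=\frac\lambda{1-\lambda}(1-F)$. Hence

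$$\mathcal D(F)=w\big(F(F-p_NF)\big)\le2\lambda\,w(F).$$

Proposition 1.8 now gives $w(F)\le e^{o(N)}(\mathcal W+\sqrt{\mathcal W w(F)})$, and so $w(F)\le\mathcal We^{o(N)}$. Apply Theorem 1.6 with $I=[m_1,m_2]$, $m=m_1$, $m'=m_2$ and $\eta=\varepsilon/2$. This yields

$$\mu^{m_1}(F^2)\le e^{-\varepsilon N/2+o(N)}+e^{-cN}.$$

Since $F(\sigma)\ge(1-e^{-1})\,\mathbb P_\sigma(\tau_B\ge1/\lambda)$ on $A$, we obtain (1.3).

For $h=0$, Lemma 1.2(ii) gives $m^*=0$, and $-\beta f(0)=s(0)=P(0)$. Also,

$$-\beta f(m_-)=\max_m\max_y\Big[s(m)+ym-\frac{y^2}{2\beta J}\Big]=\max_y\Big[P(y)-\frac{y^2}{2\beta J}\Big]$$

by Legendre duality. This is (1.4). ∎

### 1.5. Outline

Section 2 contains the equilibrium estimates. In Section 3 we construct a random configuration that depends continuously on Gaussian inputs and whose law is dominated by the spin glass Gibbs measure, up to a factor $e^{\varepsilon N}$. Section 4 transfers its connectivity to the Gibbs measure and proves Theorems 1.6 and 1.7. Section 5 proves Proposition 1.8, and Section 6 treats the dilute model.

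## 2. Equilibrium analysis via the Parisi formula

### 2.1. Preliminaries

For a given $y$, let

$$\pi_g(\sigma)=e^{\beta K_g(\sigma)+yNm(\sigma)}/Z_g^y$$

be the Gibbs measure of the spin glass in the field $y$. If $|\sigma-\sigma'|\le\varepsilon\sqrt N$, then

$$|K_g(\sigma)-K_g(\sigma')|\le\|G\|\,\varepsilon N,\qquad|m(\sigma)-m(\sigma')|\le\varepsilon .\tag{2.1}$$

Since the binary entropy of $t$ is at most $2\sqrt t$,

$$\#\{\sigma':|\sigma-\sigma'|\le\varepsilon\sqrt N\}\le e^{\varepsilon N}.\tag{2.2}$$

We also use

$$|\log\pi_g(\sigma)-\log\pi_{g'}(\sigma)|\le\beta N\|G(g)-G(g')\|\tag{2.3}$$

and the standard bound $\mathbb P(\|G\|>2+t)\le2e^{-Nt^2/4}$.

The following properties of $u=u^\zeta$ are in [AC, JT]. It is even in $x$, with $|u_x|<1$ and $0<u_{xx}\le1$. Its spatial derivatives of positive order are bounded and continuous. Together with $u$, they depend continuously on $\zeta$, from the weak topology to the uniform norm, and Itô's formula applies to them. Let

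$$dX_t=\beta^2\alpha(t)u_x(t,X_t)\,dt+\beta\,dW_t,\qquad X_0=y,$$

and put $M_t=u_x(t,X_t)$ and $S_t=u_{xx}(t,X_t)$. Then $dM_t=\beta S_t\,dW_t$. Define

$$Q(t)=\mathbb EM_t^2,\qquad r(t)=Q'(t)=\beta^2\,\mathbb ES_t^2>0,\qquad\kappa(t)=\mathbb ES_t .$$

For $\zeta=\zeta_y$, the optimality conditions [C17, JT] state that $Q(q)=q$ and $r(q)\le1$ on the support. By Theorem 1.1,

$$Q(t)=t\ \text{ and }\ r(t)\le1\ \text{ on }[q_0,q_1],\qquad r(t)=1\ \text{ on }(q_0,q_1).\tag{2.4}$$

### 2.2. The mesoscopic free energy

The convex function $P$ is touched from above at $y$ by the smooth function obtained by freezing $\zeta=\zeta_y$ in (1.1). Hence $P$ is differentiable, and so $C^1$, with

$$P'(y)=u^{\zeta_y}_x(0,y).$$

As $|y|\le P(y)\le|y|+P(0)$, the range of $P'$ is $(-1,1)$. If $P'(y)=m$, then $s(m)=P(y)-ym$.

For $a,\lambda>0$ we have $\pi_g(m(\sigma)\ge P'(y)+a)\le e^{-N\lambda(P'(y)+a)}Z_g^{y+\lambda}/Z_g^y$, and similarly for the lower tail. Take $\lambda$ small and use Gaussian concentration of $\log Z^y_g$ and $\log Z^{y+\lambda}_g$. This gives $c(a)>0$ such that, for large $N$,

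$$\mathbb E\,\pi_g\big(|m(\sigma)-P'(y)|>a\big)\le e^{-c(a)N}.\tag{2.5}$$

*Proof of Lemma 1.2.* (i) The function $s$ is bounded, concave and upper semicontinuous on $[-1,1]$, hence continuous. Put $s_N(m)=N^{-1}\log\sum_{\mathcal S_N[m]}e^{\beta K_g}$. For $m,m'\in\Gamma_N$, each point of $\mathcal S_N[m]$ is within distance $\sqrt{2N|m-m'|}$ of $\mathcal S_N[m']$. If $\|G\|\le3$, then (2.1) and (2.2) give

$$|s_N(m)-s_N(m')|\le(1+3\beta)\sqrt{2|m-m'|}.$$

It therefore suffices to prove $s_N(m)\to s(m)$ almost surely for each fixed $m=P'(y)$. The upper bound follows from $s_N(m)\le N^{-1}\log Z_g^y-y\,m(N)$. By (2.5), eventually some slice with magnetisation within $a$ of $m$ has $\pi_g$-mass at least $1/(2N+2)$. Together with the last display and $a\downarrow0$, this gives the lower bound.

(ii) Let $\zeta$ be arbitrary and $y>0$. Differentiating the equation for $u$ three times shows that

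$$u_{xxx}(t,X_t)\exp\Big(3\beta^2\int_0^t\alpha(v)S_v\,dv\Big)$$

is a bounded martingale. Stop it at time $1$ or at the first zero of $X$. Since $u_{xxx}(t,0)=0$ and $u_{xxx}(1,x)<0$ for $x>0$, we get $u_{xxx}(0,y)<0$ (compare [L2]).

Thus $v\mapsto u^\zeta(0,\sqrt v)$ is strictly concave. The minimum in (1.1) is attained, so $v\mapsto P(\sqrt v)$ is strictly concave too. Hence $P'(y)/y$ decreases strictly on $(0,\infty)$, with limit $0$ at infinity.

By uniqueness, $\zeta_y\to\zeta_0$ as $y\to0$, so $P'(y)/y\to u^{\zeta_0}_{xx}(0,0)$. This limit is $1$ for $\beta\le1$, where $\zeta_0=\delta_0$. It is $1/\beta$ for $\beta>1$, where $r(0)=1$ by (2.4).

At each point $m=P'(y)>0$ where the concave function $s$ is differentiable,

$$\beta f'(m)=y\,\big(1-\beta JP'(y)/y\big).$$

The claim follows by reading off the sign. ∎

### 2.3. The diffusion beyond the support

From now on $\zeta=\zeta_y$ and $\bar m=P'(y)=M_0$. For $t\in[q_1,1]$ we have $\alpha=1$ and $u(t,x)=\log2\cosh x+\beta^2(1-t)/2$. We use these formulas to extend $u$ and $X$ to all $t\ge q_1$. On this half-line, $M_t=\tanh X_t$, $S_t=\operatorname{sech}^2X_t$ and $\kappa=1-Q$. Itô's formula gives $\frac d{dt}\mathbb E\operatorname{sech}X_t=-\frac{\beta^2}2\mathbb E\operatorname{sech}X_t$, so

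$$1-Q(t)\le e^{-\beta^2(t-q_1)/2},\qquad t\ge q_1.\tag{2.6}$$

The next lemma is proved for $y=0$ in [O]. The division into two cases follows the replica symmetric argument in [L1].

**Lemma 2.1.** *We have $r(t)\le1$ for all $t\ge q_0$.*

*Proof.* By (2.4), only $t>q_1$ needs to be considered.

*Case 1: $|y|\le\beta^2q_1$.* Let $Y=y+\beta W$. Then $du(v,Y_v)=u_x\,dY_v-\frac{\beta^2}2\alpha u_x^2\,dv$. By Girsanov's theorem, the law of $X$ on $[0,t]$ has density

$$\exp\Big(\int_0^t\alpha(v)\,du(v,Y_v)\Big)=\exp\Big(u(t,Y_t)-\int u(q,Y_q)\,\zeta(dq)\Big)$$

with respect to the law of $Y$. Hence the density of $|X_t|$ is proportional to

$$\cosh x\,\cosh\Big(\frac{yx}{\beta^2t}\Big)e^{-x^2/(2\beta^2t)}R(x),\qquad R(x)=\mathbb E\Big[e^{-\int u(q,|Y_q|)\zeta(dq)}\,\Big|\,|Y_t|=x\Big].$$

The transition densities of $|Y|$ are multiples of $e^{-(a^2+b^2)/(2v)}\cosh(ab/v)$, which is totally positive of order two in $(a,b)$. So the law of $|Y|$ given $|Y_t|=x$ increases stochastically with $x$ [KR]. Since $u(q,\cdot)$ increases on $[0,\infty)$, the function $R$ is nonincreasing.

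As $|y|\le\beta^2t$, the density of $|X_t|$ is therefore $k(x)\cosh^2x$ with $k\ge0$ nonincreasing. By Itô's formula,

$$r'(t)=\beta^4\,\mathbb E[4S_t^2-6S_t^3]=\beta^4\int_0^\infty(\operatorname{sech}^2)''(x)\,k(x)\,dx .$$

This is nonpositive, because $\int_0^a(\operatorname{sech}^2)''\le0$ for every $a>0$. Thus $r(t)\le r(q_1)\le1$.

*Case 2: $|y|>v:=\beta^2q_1$.* Here $q_1=Q(q_1)\ge\bar m^2>0$. The function $\psi(t,x)=\mathbb E\operatorname{sech}^2(x+\beta W_{q_1-t})$ is even in $x$ and decreases in $|x|$. So $\psi(t,X_t)$ has drift $\beta^2\alpha u_x\psi_x\le0$ on $[0,q_1]$, and

$$1-q_1=\mathbb E\psi(q_1,X_{q_1})\le\psi(0,y)\le\psi(0,v)\le\frac1{1+v}.$$

For the last step, note that $\psi(0,v)$ is the minimal mean square error for estimating a uniform sign in Gaussian noise at signal-to-noise ratio $v$. The best linear estimator has error $1/(1+v)$.

The display rearranges to $\beta^2(1-q_1)\le1$. Hence $r(t)\le\beta^2\kappa(t)\le\beta^2(1-q_1)\le1$. ∎

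The following two quantities will be the energy and the entropy of the configuration built in Section 3:

$$\mathsf e=\beta\int_0^{q_0}\kappa\,dt+\beta\int_{q_0}^\infty r\kappa\,dt,\qquad\mathsf s=\frac{\beta^2}2\int_{q_1}^\infty(1-r)\kappa\,dt .$$

**Lemma 2.2.** *We have $\beta\mathsf e+\mathsf s+y\bar m=P(y)$.*

*Proof.* Let $\mathsf h(x)=\log2\cosh x-x\tanh x$. For $t\ge q_1$, the drift of $\mathsf h(X_t)$ is $-\beta^2S_t/2$, and $\mathbb E\mathsf h(X_t)\to0$ by (2.6). So $\frac{\beta^2}2\int_{q_1}^\infty\kappa=\mathbb E\mathsf h(X_{q_1})$. Also $\int_{q_1}^\infty r\kappa=(1-q_1)^2/2$. With (2.4),

$$\beta\mathsf e+\mathsf s=\beta^2\int_0^{q_1}\kappa\,dt+\frac{\beta^2}4(1-q_1)^2+\mathbb E\mathsf h(X_{q_1}).$$

Itô's formula for $u(t,X_t)-X_tM_t$ on $[0,q_1]$ gives

$$\mathbb E\mathsf h(X_{q_1})+\frac{\beta^2}2(1-q_1)=u(0,y)-y\bar m-\frac{\beta^2}2\int_0^{q_1}\alpha Q\,dt-\beta^2\int_0^{q_1}\kappa\,dt .$$

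Now use $\alpha(t)Q(t)=t\alpha(t)$ on $[0,q_1]$ and $(1-q_1)-\frac12(1-q_1)^2=\int_{q_1}^1t\,dt$. ∎

## 3. A continuous approximation of the Gibbs measure

**Proposition 3.1.** *Fix $y\in\mathbb R$ and $\varepsilon>0$. For each $N$ there are a map $\mathbf v(g,\boldsymbol\omega)\in\mathbb R^N$ and a set $\mathcal G$ of pairs $(g,\boldsymbol\omega)$ with the properties below. Here $\boldsymbol\omega$ is a standard Gaussian array, independent of $g$, with $N$ rows and a fixed number of columns, and $\hat\sigma=\operatorname{sign}\mathbf v\in\mathcal S_N$, with $\operatorname{sign}0=1$.*

*(a) $\mathbb P(\mathcal G)\to1$. On $\mathcal G$, $|\mathbf v-\hat\sigma|\le\varepsilon\sqrt N$ and $|m(\hat\sigma)-\bar m|\le\varepsilon$.*

*(b) $\mathbb P(\mathcal G,\ \hat\sigma=\sigma\mid g)\le e^{\varepsilon N}\pi_g(\sigma)$ for all $g$ and $\sigma$.*

*(c) There is $C_\varepsilon$, independent of $N$, such that for $\|G(g)\|,\|G(g')\|\le6$,*

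$$|\mathbf v(g,\boldsymbol\omega)-\mathbf v(g',\boldsymbol\omega')|\le C_\varepsilon\big(\sqrt N\,\|G(g)-G(g')\|+|\boldsymbol\omega-\boldsymbol\omega'|\big).$$

*(d) Permuting the sites permutes the coordinates of $\mathbf v$ and preserves $\mathcal G$.*

### 3.1. State evolution

Let $\omega$ be a standard Gaussian vector of fixed dimension. Consider finitely many *queries*

$$U^j=\phi_j(Z^1,\dots,Z^j,\omega),\qquad j\ge0,$$

where the $\phi_j$ are smooth and bounded, with bounded derivatives. The *responses* $Z^{j+1}$ are centred, jointly Gaussian and independent of $\omega$, with $\mathbb E[Z^{i+1}Z^{j+1}]=\mathbb E[U^iU^j]$.

Bold letters denote the corresponding vectors in $\mathbb R^N$. The rows of $\boldsymbol\omega$ are independent copies of $\omega$, functions act coordinatewise, and

$$\mathbf u^j=\phi_j(\mathbf z^1,\dots,\mathbf z^j,\boldsymbol\omega),\qquad\mathbf z^{j+1}=G\mathbf u^j-\sum_{i=1}^j\mathbb E[\partial_i\phi_j]\,\mathbf u^{i-1}.\tag{3.1}$$

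We use the state evolution theorem ([JM]; see [M, Proposition 2.1] for the form with memory). For every $\psi$ with $|\psi(a)-\psi(b)|\le C(1+|a|+|b|)|a-b|$, it states that

$$\frac1N\sum_{i=1}^N\psi(\mathbf z^1_i,\mathbf z^2_i,\dots,\boldsymbol\omega_i)\longrightarrow\mathbb E\psi(Z^1,Z^2,\dots,\omega)\quad\text{in probability}.$$

The theorem is often stated with empirical averages of $\partial_i\phi_j$ in (3.1). Replacing these by their limits changes the iterates by $o(\sqrt N)$.

By (3.1) and Gaussian integration by parts, $N^{-1}\langle\mathbf u^l,G\mathbf u^j\rangle\to\mathbb E[U^lZ^{j+1}]+\mathbb E[U^jZ^{l+1}]$. Hence, for constants $a_j$,

$$\frac1NK_g\Big(\sum_ja_j\mathbf u^j\Big)\longrightarrow\mathbb E\Big[\sum_ja_jU^j\cdot\sum_ja_jZ^{j+1}\Big].\tag{3.2}$$

### 3.2. Proof of Proposition 3.1

The construction has three parameters: a horizon $T>1$ and integers $L,n$. Limits are taken in the order $N\to\infty$ (in probability), then $L,n\to\infty$, then $T\to\infty$.

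**Step 1. The time interval $[0,q_0]$.** If $q_0=0$, then $\bar m=y=0$. In that case we skip this step and put $U^L=Z^L=Z^{L+1}=0$.

Otherwise let $\phi(z)=u_x(q_0,y+\beta z)$, so that $M_{q_0}=\phi(W_{q_0})$. Use the constant query $U^0=\pm\sqrt{q_0}$, with the sign of $\bar m$, followed by $U^j=\phi(Z^j)$ for $1\le j\le L$. Since $Q(q_0)=q_0$, every $Z^j$ has variance $q_0$.

The covariances $c_j=\mathbb E[Z^jZ^{j+1}]$ satisfy $c_1\in[0,q_0]$ and $c_{j+1}=\Psi(c_j)$. Here $\Psi(c)=\sum_i\hat\phi_i^2(c/q_0)^i$, where the $\hat\phi_i$ are the normalised Hermite coefficients of $\phi(\sqrt{q_0}\,\cdot)$. Since $\phi$ is not affine, $\Psi$ is increasing and strictly convex on $[0,q_0]$. Moreover, $\Psi(q_0)=q_0$ and $\Psi'(q_0)=r(q_0)\le1$.

So $\Psi(c)>c$ for $c<q_0$, and $c_j\to q_0$. Consequently

$$\mathbb E[U^LZ^{L+1}]\longrightarrow\mathbb E[M_{q_0}W_{q_0}]=\beta\int_0^{q_0}\kappa\,dt\qquad(L\to\infty).\tag{3.3}$$

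**Step 2. The time interval $[q_0,T]$.** Let $\delta=(T-q_0)/n$, $t_k=q_0+k\delta$ and $r_k=r(t_k)$. By Lemma 2.1, $r_k\le1$. Let $\omega=(B^0,\xi^0,\dots,\xi^{n-1})$, and let $\chi(x)=n\tanh(x/n)$.

Starting from $X^0=y+\beta Z^L$ and $M^0=U^L$, define for $0\le k<n$

$$\begin{aligned}
D^k&=\sqrt{r_k}\,B^k+\sqrt{1-r_k}\,\xi^k,\qquad S^k=u_{xx}(t_k,X^k),\\
X^{k+1}&=X^k+\beta^2\alpha(t_k)u_x(t_k,X^k)\,\delta+\beta\sqrt\delta\,D^k,\\
M^{k+1}&=M^k+\beta\sqrt\delta\,S^k\chi(D^k).
\end{aligned}$$

Let $a_k>0$ be the $L^2$ norm of $M^{k+1}-M^k$. The next query is $V^k=(M^{k+1}-M^k)/a_k$, and $B^{k+1}$ is its response.

By induction, the $B^k$ are independent standard Gaussian variables, independent of the $Z^j$ and the $\xi^j$. Indeed, suppose this holds up to index $k$. Since $\chi$ is odd, $V^k$ is then orthogonal to all earlier queries, so $B^{k+1}$ is uncorrelated with all earlier responses.

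In particular the $D^k$ are independent standard Gaussian variables. The recursion is thus an Euler scheme for $(X,M)$ under the coupling $Z^L=W_{q_0}$, $\sqrt\delta D^k=W_{t_{k+1}}-W_{t_k}$. The coefficients are bounded and Lipschitz in space, and $\mathbb E(\chi(D^k)-D^k)^2\to0$. Gronwall's lemma and the Itô isometry give, uniformly in $L$,

$$\max_k\ \mathbb E\big[(X^k-X_{t_k})^2+(M^k-M_{t_k})^2\big]\to0\qquad(n\to\infty).\tag{3.4}$$

It follows that $a_k^2/\delta-r_k\to0$ and $\mathbb ES^k-\kappa(t_k)\to0$, uniformly in $k$.

Set $\mathbf v=\mathbf m^n$. All queries are bounded and Lipschitz, so (c) follows from (3.1) by induction. The mean of the coordinates of $\mathbf v$ tends to $\mathbb EM^n=\bar m$. By (3.4) and (2.6), at fixed $T$,

$$N^{-1}|\mathbf v-\hat\sigma|^2\longrightarrow\mathbb E(1-|M_T|)^2\le1-Q(T)\le e^{-\beta^2(T-1)/2}.\tag{3.5}$$

**Step 3. Energy.** We have $M^n=U^L+\sum_ka_kV^k$. Also $\mathbb E[V^kZ^{L+1}]=\mathbb E[U^LB^k]=0$, and $\mathbb E[V^jB^k]=0$ for $j\ne k$. So (3.2) gives

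$$\frac1NK_g(\mathbf v)\longrightarrow\mathbb E[U^LZ^{L+1}]+\sum_{k=1}^{n-1}a_{k-1}\,\beta\sqrt{\delta r_k}\;\mathbb E[S^k]\;\mathbb E[\chi'(D^k)].$$

The sum converges to $\beta\int_{q_0}^Tr\kappa\,dt$. By (3.3) and (3.5), $N^{-1}K_g(\hat\sigma)$ tends to $\mathsf e$ in the iterated limit.

**Step 4. Entropy.** Put $\lambda_k=\beta\sqrt{\delta(1-r_k)}$ and, for $\mathbf x\in\mathbb R^N$,

$$\Lambda(\mathbf x)=\sum_{k<n}\Big(\lambda_k\langle\mathbf x-\mathbf m^k,\boldsymbol\xi^k\rangle-\tfrac12\lambda_k^2\,|\mathbf x-\mathbf m^k|^2\Big).$$

For fixed $g$, the vector $\mathbf m^k$ depends only on $\mathbf b^0,\boldsymbol\xi^0,\dots,\boldsymbol\xi^{k-1}$. Integrating out $\boldsymbol\xi^{n-1},\dots,\boldsymbol\xi^0$ in turn gives

$$\mathbb E[e^{\Lambda(\mathbf x)}\mid g]=1\qquad\text{for every fixed }\mathbf x.\tag{3.6}$$

On the other hand, state evolution and (3.4) give

$$\begin{aligned}\frac1N\Lambda(\mathbf v)&\longrightarrow\sum_{k<n}\lambda_k^2\Big(\mathbb E[S^k]\,\mathbb E[\chi'(D^k)]-\tfrac12\mathbb E(M^n-M^k)^2\Big)\\&\longrightarrow\beta^2\int_{q_0}^T(1-r(t))\Big(\kappa(t)-\tfrac12[Q(T)-Q(t)]\Big)dt .\end{aligned}$$

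The integrand vanishes on $(q_0,q_1)$, and $Q(T)-Q(t)\le\kappa(t)$ for $t\ge q_1$. So the limit is at least $\frac{\beta^2}2\int_{q_1}^T(1-r)\kappa\,dt$.

For large $n$, with probability tending to one, all $|\mathbf m^k|\le2\sqrt N$ and $|\sum_k\lambda_k\boldsymbol\xi^k|\le2\beta\sqrt{TN}$. Then $|\nabla\Lambda|\le(2\beta\sqrt T+4\beta^2T)\sqrt N$ on the segment from $\mathbf v$ to $\hat\sigma$. The bound (3.5) decays exponentially in $T$, so $N^{-1}\Lambda(\hat\sigma)$ is at least $\mathsf s$ in the iterated limit.

**Step 5. Conclusion.** Let $\mathcal G$ be the set on which the two inequalities in (a) hold and

$$\Lambda(\hat\sigma)+\log\pi_g(\hat\sigma)\ge-\varepsilon N .$$

By Steps 2–4, Lemma 2.2 and (1.1), we can fix $T,L,n$ so that $\mathbb P(\mathcal G)\to1$. By (3.6) and Markov's inequality,

$$\mathbb P(\mathcal G,\ \hat\sigma=\sigma\mid g)\le\mathbb P\big(e^{\Lambda(\sigma)}\ge e^{-\varepsilon N}/\pi_g(\sigma)\ \big|\ g\big)\le e^{\varepsilon N}\pi_g(\sigma).$$

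This is (b), and (d) holds by construction. ∎

## 4. Capacity estimates

### 4.1. A weak Poincaré inequality for the spin glass in a field

Fix $y\in\mathbb R$ and $\eta>0$, and recall that $\bar m=P'(y)$. Define the localised Dirichlet form

$$\mathcal E_g(F)=\sum_{\sigma:\,|m(\sigma)-\bar m|\le\eta}\ \sum_{\sigma'\sim\sigma}\pi_g(\sigma)\,[F(\sigma)-F(\sigma')]^2 .$$

**Proposition 4.1.** *There is $c>0$ such that, for large $N$, with probability at least $1-e^{-cN}$,*

$$\operatorname{Var}_{\pi_g}(F)\le e^{\eta N}\mathcal E_g(F)+e^{-cN}\qquad\text{for all }F:\mathcal S_N\to[0,1].$$

The configurations produced in Section 3 might cover only an exponentially small part of the Gibbs measure. To reach the rest, we use the following known results.

* **Disorder chaos** (Chen [C13, C17]). Let $g,g'$ be jointly Gaussian copies of the disorder with coordinatewise correlation in $(0,1)$. There is a number $q$ such that, for every $a>0$, the quantity $\mathbb E\,\pi_g\otimes\pi_{g'}(|N^{-1}\langle\sigma,\sigma'\rangle-q|>a)$ is exponentially small in $N$.
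* **Transport inequality** [OV]. If $\rho$ has a log-concave density with respect to the standard Gaussian measure, then $W_2(\rho',\rho)^2\le2\,\mathrm{KL}(\rho'|\rho)$ for every $\rho'$.
* **Bretagnolle–Huber inequality** [Ts, Lemma 2.6]. Probability densities satisfy $\int\min(p,p')\ge\frac12e^{-\mathrm{KL}(p|p')}$.

*Proof of Proposition 4.1.* In this proof $C$ denotes constants that depend only on $\beta$ and $y$, and $N$ is large. Let $0<\theta<\min(1,\eta/2)$ be a small number, fixed at the end in terms of $\beta,y,\eta$. Put $\delta=\theta^3$.

**Step 1. Two replicas.** Let $x=(x^1,x^2)$ consist of two independent copies of $g$, and let $\gamma$ be its law. Put

$$\|x\|=\max_i\|G(x^i)\|,\qquad g(t)=x^1\cos t+x^2\sin t,\qquad\Pi_x=\pi_{g(0)}\otimes\pi_{g(\theta)},\qquad\mathcal E_x=\mathcal E_{g(0)}.$$

By (2.3),

$$\Pi_{x'}\le e^{CN\|x-x'\|}\,\Pi_x,\qquad\mathcal E_{x'}\le e^{CN\|x-x'\|}\,\mathcal E_x .\tag{4.1}$$

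The *type* of a pair $\bar\sigma=(\sigma,\sigma')$ is $(m(\sigma),m(\sigma'),N^{-1}\langle\sigma,\sigma'\rangle)$. The pairs of a given type form one orbit under permutations of the sites, and there are at most $(N+1)^3$ orbits.

Let $q$ be given by disorder chaos for the correlation $\cos\theta$. Call a pair, or its orbit, *typical* if its type is within $\delta^2/12$ of $(\bar m,\bar m,q)$ in each coordinate. By (2.5) and disorder chaos, there is $c_1>0$ such that

$$\mathbb E\,\Pi_x(\bar\sigma\text{ is not typical})\le e^{-c_1N}.\tag{4.2}$$

In a pair of type $(t_1,t_2,t_3)$, the pattern $(i,j)\in\{\pm1\}^2$ occurs at $\frac N4(1+it_1+jt_2+ijt_3)$ sites. So a typical pair can be moved into any typical orbit by changing at most $\delta^2N/4$ sites. This moves each component by at most $\delta\sqrt N$.

Call a set of pairs *$x$-separated* if there is a function $F$ such that

$$[F(\sigma)-F(\sigma')]^2>e^{\eta N}\mathcal E_x(F)\qquad\text{for all }(\sigma,\sigma')\text{ in the set}.\tag{4.3}$$

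For a given set this is an open condition on $x$. We may therefore choose, measurably in $x$, an $x$-separated set $A_x$ of maximal $\Pi_x$-mass. With $\varepsilon=\frac13\min(c_1,\delta)$, we claim that

$$\mathbb E\,\Pi_x(A_x)\le e^{-\varepsilon N}.\tag{4.4}$$

The claim implies the proposition. Indeed, for every $F$ with values in $[0,1]$,

$$\operatorname{Var}_{\pi_{g(0)}}(F)\le\sum_{\sigma,\sigma'}\Pi_x(\sigma,\sigma')[F(\sigma)-F(\sigma')]^2\le e^{\eta N}\mathcal E_x(F)+\Pi_x(A_x),$$

and Markov's inequality gives the result with $c=\varepsilon/2$.

Suppose that (4.4) fails for arbitrarily large $N$. For such $N$, some orbit $O$ satisfies $\mathbb E\,\Pi_x(A_x\cap O)\ge e^{-2\varepsilon N}$. By (4.2), $O$ is typical. By symmetry, $\mathbb E\,\Pi_x(\bar\sigma)\le1/|O|$ for each $\bar\sigma\in O$. Hence the set

$$O_1=\Big\{\bar\sigma\in O:\ \mathbb E\big[\Pi_x(\bar\sigma)\mathbf 1_{\bar\sigma\in A_x}\big]\ge\frac{e^{-2\varepsilon N}}{2|O|}\Big\}\quad\text{satisfies}\quad|O_1|\ge\tfrac12e^{-2\varepsilon N}|O| .\tag{4.5}$$

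**Step 2. Pairs joined by a path.** Apply Proposition 3.1 with this $\varepsilon$. Take independent arrays $\boldsymbol\omega,\boldsymbol\omega'$ and an integer $\ell$. For $0\le j\le\ell$, put

$$g_j=g(j\theta/\ell),\qquad\boldsymbol\omega_j=\boldsymbol\omega\cos\frac{j\pi}{2\ell}+\boldsymbol\omega'\sin\frac{j\pi}{2\ell},\qquad\sigma^j=\hat\sigma(g_j,\boldsymbol\omega_j).$$

Let $\Omega$ be the event that all of the following hold:

* $\|x\|\le3$, and $(g_j,\boldsymbol\omega_j)\in\mathcal G$ for every $j$;
* $|\sigma^{j+1}-\sigma^j|\le\delta\sqrt N$ for every $j<\ell$;
* the pair $(\sigma^0,\sigma^\ell)$ is typical.

Each $(g_j,\boldsymbol\omega_j)$ has the law of $(g,\boldsymbol\omega)$. By (a), (c) and $3\varepsilon\le\delta$, we can fix $\ell$, independent of $N$, so that the first two conditions hold with probability tending to one.

The arrays $\boldsymbol\omega_0$ and $\boldsymbol\omega_\ell$ are independent. So, by (b), the law of $(\sigma^0,\sigma^\ell)$ given $x$, restricted to the first condition, is at most $e^{2\varepsilon N}\Pi_x$. With (4.2), this shows that $\mathbb P(\Omega)\to1$.

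On $\Omega$, choose $\bar\sigma^*$ uniformly among the pairs in $O$ whose components are within $\delta\sqrt N$ of $\sigma^0$ and $\sigma^\ell$, respectively. Define the subprobability measure

$$\hat\Pi_x(\bar\sigma)=\mathbb P(\Omega,\ \bar\sigma^*=\bar\sigma\mid x).$$

It satisfies

$$\mathbb E\,\hat\Pi_x(\bar\sigma)=\frac{\mathbb P(\Omega)}{|O|}\ge\frac1{2|O|}\quad(\bar\sigma\in O),\qquad\hat\Pi_x\le e^{C\delta N}\Pi_x .\tag{4.6}$$

The first relation follows from (d). The second follows from the domination just noted, (2.1) and (2.2).

We also claim that, for all $x$ and $F$,

$$\sum_{\sigma,\sigma'}\hat\Pi_x(\sigma,\sigma')[F(\sigma)-F(\sigma')]^2\le e^{C\theta N}\mathcal E_x(F).\tag{4.7}$$

We may assume $\|x\|\le3$. On $\Omega$, join the components of $\bar\sigma^*$ by concatenating shortest paths of spin flips through $\sigma^0,\dots,\sigma^\ell$. This path has at most $(\ell+2)N$ steps. Each of its points lies within $\delta\sqrt N$ of some $\sigma^j$, so its magnetisation is within $\varepsilon+\delta\le\eta$ of $\bar m$.

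By (b) and (2.1)–(2.3), the probability given $x$ that $\Omega$ occurs and the path visits a given $\sigma$ is at most

$$\sum_{j=0}^\ell\ \sum_{\sigma':\,|\sigma'-\sigma|\le\delta\sqrt N}e^{\varepsilon N}\pi_{g_j}(\sigma')\le e^{C\theta N}\pi_{g(0)}(\sigma).$$

The Cauchy–Schwarz inequality along the path now gives (4.7).

**Step 3. Separated and joined pairs overlap after smoothing.** Fix $\bar\sigma\in O_1$. Let $\rho,\rho',\rho''$ be the probability measures in $x$ that are proportional, respectively, to

$$\Pi_x(\bar\sigma)\,\gamma(dx),\qquad\Pi_x(\bar\sigma)\mathbf 1_{\bar\sigma\in A_x}\,\gamma(dx),\qquad\hat\Pi_x(\bar\sigma)\,\gamma(dx).$$

The function $x\mapsto\log\Pi_x(\bar\sigma)$ is concave, since it is an affine function minus two logarithmic partition functions. By (4.5) and (4.6), both $\rho'$ and $\rho''$ have density at most $e^{C\delta N}$ with respect to $\rho$. The transport inequality and the triangle inequality give $W_2(\rho',\rho'')^2\le C\delta N$.

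Let $\varphi_0$ be the centred Gaussian density with covariance $\theta^2\,\mathrm{Id}$. Joint convexity of relative entropy, applied to an optimal coupling, gives

$$\mathrm{KL}(\rho'*\varphi_0\,|\,\rho''*\varphi_0)\le\frac{W_2(\rho',\rho'')^2}{2\theta^2}\le C\theta N .$$

Let $\varphi(z)=\varphi_0(z)\mathbf 1_{\|z\|\le5\theta}$. The truncation removes mass at most $e^{-N}$. For small $\theta$, the Bretagnolle–Huber inequality therefore yields

$$\int\min(\rho'*\varphi,\ \rho''*\varphi)\,dz\ge\tfrac12e^{-C\theta N}-2e^{-N}\ge\tfrac14e^{-C\theta N}.$$

Now define, for all pairs $\bar\sigma$,

$$a(z,\bar\sigma)=\int\Pi_x(\bar\sigma)\mathbf 1_{\bar\sigma\in A_x}\,\varphi(z-x)\,\gamma(dx),\qquad b(z,\bar\sigma)=\int\hat\Pi_x(\bar\sigma)\,\varphi(z-x)\,\gamma(dx).$$

For $\bar\sigma\in O_1$, these are multiples of $\rho'*\varphi$ and $\rho''*\varphi$, with factors at least $e^{-2\varepsilon N}/(2|O|)$. Summing over $O_1$ and using (4.5), we get

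$$\mathcal I:=\sum_{\bar\sigma}\int\min(a,b)\,dz\ge e^{-C\theta N}.\tag{4.8}$$

**Step 4. Contradiction.** Let $\|x-x'\|\le10\theta$, and let $F$ satisfy (4.3) on $A_x$. By (4.7), (4.1) and Markov's inequality,

$$\hat\Pi_{x'}(A_x)\le e^{(C\theta-\eta)N}.\tag{4.9}$$

If $\mathcal E_x(F)=0$, the same bounds show that the left side is zero.

Put $k(z)=\int\varphi(z-x)\gamma(dx)>0$. Then $\sum_{\bar\sigma}\int k(z)\Pi_z(\bar\sigma)\,dz\le1$. By $\min(a,b)\le\sqrt{ab}$ and the Cauchy–Schwarz inequality,

$$\begin{aligned}\mathcal I^2&\le\sum_{\bar\sigma}\int\frac{a(z,\bar\sigma)\,b(z,\bar\sigma)}{k(z)\,\Pi_z(\bar\sigma)}\,dz\\&=\int\frac{dz}{k(z)}\iint\gamma(dx)\gamma(dx')\,\varphi(z-x)\varphi(z-x')\sum_{\bar\sigma\in A_x}\frac{\Pi_x(\bar\sigma)}{\Pi_z(\bar\sigma)}\,\hat\Pi_{x'}(\bar\sigma).\end{aligned}$$

On the support of the integrand, $\|z-x\|$ and $\|z-x'\|$ are at most $5\theta$. So (4.1) and (4.9) bound the inner sum by $e^{(C\theta-\eta)N}$. Since $\int k\le1$, we obtain $\mathcal I^2\le e^{(C\theta-\eta)N}$.

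For $\theta$ small enough this contradicts (4.8). Hence (4.4) holds. ∎

### 4.2. Joining the slices

*Proof of Theorem 1.6.* We may assume that $\|G\|\le3$. By (2.1), the energies of neighbouring configurations then differ by $O(\sqrt N)$. In particular, $p_N(\sigma,\sigma')=e^{o(N)}$ uniformly over $\sigma\sim\sigma'$.

For each $\bar m\in I$, choose $y$ with $P'(y)=\bar m$. These values of $y$ are bounded. Below, $C$ depends only on $\beta$, $J$, $I$ and a bound on $|h|$.

If $|m(\sigma)-\bar m|\le\eta$, then $\pi_g(\sigma)\le e^{N(\beta f(\bar m)+C\eta)}e^{-\beta H_N(\sigma)}$ for large $N$. Hence

$$\mathcal E_g(F)\le e^{N(\beta f(\bar m)+C\eta)}\mathcal D(F).$$

Let $c_{\bar m}\le\eta$ be the constant from Proposition 4.1. It does not depend on $J$ or $h$. The continuous function $m\mapsto s(m)+ym-P(y)$ vanishes at $\bar m$. So, by Lemma 1.2, $\pi_g(\mathcal S_N[m])\ge e^{-c_{\bar m}N/2}$ for all $m$ in a fixed neighbourhood of $\bar m$ and large $N$. Moreover,

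$$\pi_g(\mathcal S_N[m])\operatorname{Var}_{\mu^m}(F)\le\operatorname{Var}_{\pi_g}(F).$$

Cover $I$ by finitely many such neighbourhoods and apply the Borel–Cantelli lemma. We obtain $c>0$ such that almost surely, for large $N$ and all $m\in I$,

$$\operatorname{Var}_{\mu^m}(F)\le\mathcal R:=e^{N(\beta\max_If+C\eta)}\mathcal D(F)+e^{-cN}.\tag{4.10}$$

Next consider two adjacent slices in this range, with magnetisations $m$ and $m'=m+2/N$. Draw $\sigma$ from $\mu^m$ and flip a uniformly chosen negative spin to obtain $\sigma'$. The mean of $[F(\sigma)-F(\sigma')]^2$ is at most $e^{\beta Nf(m)+o(N)}\mathcal D(F)$.

The law of $\sigma'$ is at most $e^{o(N)}\mu^{m'}$. By (4.10), the mean of $[F(\sigma')-\mu^{m'}(F)]^2$ is therefore at most $e^{o(N)}\mathcal R$. Together, these bounds give

$$|\mu^m(F)-\mu^{m'}(F)|^2\le e^{o(N)}\mathcal R .$$

Summing the differences over at most $N$ slices extends this bound to all $m,m'\in I$.

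The left side in Theorem 1.6 equals

$$\operatorname{Var}_{\mu^m}(F)+\operatorname{Var}_{\mu^{m'}}(F)+|\mu^m(F)-\mu^{m'}(F)|^2 .$$

Since $\eta$ was arbitrary, the theorem follows after halving $c$. ∎

### 4.3. Asymptotics of the capacity

*Proof of Theorem 1.7.* For the lower bound, apply Theorem 1.6 to $F=h_{A,B}$, with $I=[m_1,m_2]$, $m=m_1$ and $m'=m_2$. The left side equals one.

For the upper bound, choose $m\in\Gamma_N$ with $m_1(N)\le m<m_2(N)$, within $4/N$ of a maximiser of $f$ on $I$. The test function $\mathbf 1_{m(\sigma)\le m}$ has Dirichlet form at most $w(\mathbf 1_{\mathcal S_N[m]})$. Lemma 1.2 concludes the proof. ∎

## 5. Estimates on the harmonic function

*Proof of Proposition 1.8.* In the setting of Theorem 1.4, each slice on which $F$ does not vanish has weight at most $\mathcal We^{o(N)}$. Hence $w(F)\le\mathcal We^{o(N)}$.

Now consider the setting of Theorem 1.3. Let $f_0$ be the function $f$ at zero field, so that $|f-f_0|\le h$. Put

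$$\eta=\beta\,[f_0(0)-f_0(m_0)]/8>0 .$$

Choose a compact interval $I\subset(0,1)$, with $m_0$ in its interior, on which $\beta[f_0-f_0(m_0)]\le\eta$. Let $c$ be the constant of Theorem 1.6 for $I$, $\eta$ and $|h|\le1$.

By Lemma 1.2(ii), we can choose $h_0\le1$ so that, for all $0\le h\le h_0$,

$$2\beta h\le\min(\eta,c/2),\qquad m_+\in I,\qquad-m_-\in I,\qquad f\ge f(m_-)\ \text{ outside }I .$$

Since $|f(m_-)-f_0(m_0)|\le h$, we then have

$$\beta\max_If\le\beta f(m_-)+2\eta,\qquad\min f\ge f(m_-)-2h,\qquad\mathcal B\ge7\eta .$$

The slices outside $I$ contribute at most $\mathcal We^{o(N)}$ to $w(F)$. A slice with $m\in I$ has weight at most $\mathcal We^{2\beta hN+o(N)}$. Since $F=0$ on $\mathcal S_N[m_+]$, Theorem 1.6 with $m'=m_+$ gives

$$\mu^m(F)\le\big(e^{3\eta N}\mathcal D(F)/\mathcal W\big)^{1/2}+e^{-cN/2}.$$

So the slices in $I$ contribute at most $e^{o(N)}\big(\sqrt{\mathcal We^{5\eta N}\mathcal D(F)}+\mathcal W\big)$. As $5\eta\le\mathcal B$, the proof is complete. ∎

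## 6. The dilute model with bounded mean degree

The error allowed in Theorem 1.5 makes simple monotone paths sufficient. The comparison with the SK model is in the spirit of Dembo, Montanari and Sen [DMS].

*Proof of Theorem 1.5.* Constants depend only on $\beta$, and all statements hold with probability tending to one. Dropping an additive constant, write

$$-H_N^{\rm dil}(\sigma)=\tfrac12\sqrt d\,Nm(\sigma)^2+\hat K(\sigma),\qquad\hat K(\sigma)=d^{-1/2}\sum_{i<j}\Big(a_{ij}-\frac dN\Big)\sigma_i\sigma_j .$$

Suppose that $\sigma,\sigma'$ differ at $tN$ sites. Then $\hat K(\sigma)-\hat K(\sigma')$ is a sum of independent centred terms, each bounded by $2/\sqrt d$, with total variance at most $4tN$. Bernstein's inequality and a union bound over the $4^N$ pairs give

$$|\hat K(\sigma)-\hat K(\sigma')|\le4N\big(\sqrt t+d^{-1/2}\big)\qquad\text{for all }\sigma,\sigma'.\tag{6.1}$$

**The partition function.** We have $\hat K(\ominus)=\hat K(\oplus)=o(N)$. By (2.2) and (6.1), a slice with $|m|=1-2t$ has weight at most

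$$\exp\Big(N\big[\beta\sqrt d\,(\tfrac12-t)+C\sqrt t+Cd^{-1/2}\big]\Big).$$

Maximising over $t$, and using $\oplus$ for a lower bound, we get

$$N^{-1}\log Z_{\beta,N}=\beta\sqrt d/2+O(d^{-1/2}).\tag{6.2}$$

**The saddle.** Let $Z_0=\sum_{\mathcal S_N[0]}e^{\beta\hat K}$. The first three derivatives of $\log Z_0$ in any one coupling are bounded. The couplings of $\hat K$ are centred, with variance $N^{-1}(1-d/N)$ and third absolute moment at most $d^{-1/2}N^{-1}$.

Replacing them one at a time by Gaussian variables of variance $1/N$ therefore changes $\mathbb E\log Z_0$ by $O(Nd^{-1/2})+o(N)$. The Efron–Stein inequality gives $\operatorname{Var}\log Z_0=O(N)$ for both laws. By Lemma 1.2,

$$N^{-1}\log Z_0=P(0)+O(d^{-1/2}).\tag{6.3}$$

**The capacity.** The test function $\mathbf 1_{m(\sigma)\le0}$ shows that $Z_{\beta,N}\operatorname{cap}(\ominus,\oplus)\le e^{o(N)}Z_0$.

Conversely, let $F(\ominus)=1$ and $F(\oplus)=0$. For each $\sigma\in\mathcal S_N[0]$, fix an increasing path from $\ominus$ to $\oplus$ through $\sigma$. The squared increments of $F$ along this path sum to at least $1/N$. Multiply this inequality by $e^{\beta\hat K(\sigma)}$ and sum over $\sigma$.

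An edge $\{\sigma',\sigma''\}$ with $m(\sigma')=m$ is used only by configurations $\sigma$ that differ from each endpoint at no more than $|m|N/2+2$ sites. Put $k=\min(\hat K(\sigma'),\hat K(\sigma''))$. By (2.2) and (6.1), the edge receives total weight at most

$$\exp\big(\beta k+CN(\sqrt{|m|}+d^{-1/2})\big).$$

Its coefficient in $\mathcal D(F)$ is at least $\exp(\beta k+\beta\sqrt d\,Nm^2/2-o(N))$. Since

$$\max_m\Big(C\sqrt{|m|}-\tfrac12\beta\sqrt d\,m^2\Big)=O(d^{-1/6}),$$

we obtain $Z_0\le e^{CNd^{-1/6}}\mathcal D(F)$. Thus

$$N^{-1}\log\big(Z_{\beta,N}\operatorname{cap}(\ominus,\oplus)\big)=N^{-1}\log Z_0+O(d^{-1/6}).$$

By spin-flip symmetry, $\mu_{\beta,N}(h_{\ominus,\oplus})=1/2$, so (1.5) gives $\mathbb E_\ominus[\tau_\oplus]=1/(2\operatorname{cap}(\ominus,\oplus))$. The theorem now follows from (6.2) and (6.3). ∎
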